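\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\G}{\mathcal G}
\newcommand{\ones}{\mathbf 1}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf{Prob}}

\title{Fastest Mixing Time on Vertex-Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every vertex-transitive graph of diameter $D\geq2$ carries a Markov chain, with uniform stationary distribution and transitions only along edges, whose total variation mixing time is $O(D^2\log D)$. The bound involves neither the degree nor the number of vertices, and it is optimal up to the logarithm. The chain is in general not reversible. Among reversible chains we obtain $O(D^4)$. For chains that share the symmetry of the graph, no bound in terms of $D$ alone is possible. Symmetry reduction, which is exact for the second-largest eigenvalue modulus, can therefore lose an unbounded factor in the mixing time. Our chains break the symmetry with a sparse random network of cycles inside the graph.
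\end{abstract}

\section{Introduction}
Among the Markov chains that move along the edges of a given graph and have uniform stationary distribution, how quickly does the best one mix? Boyd, Diaconis, Parrilo and Xiao \cite{BDPX} studied this question on graphs with symmetries, measuring speed by the second-largest eigenvalue modulus (SLEM). Here we measure it by the mixing time itself. We determine its worst case over all vertex-transitive graphs of a given diameter, up to a logarithm of the diameter.

\subsection{The fastest mixing time problem}
Let $\G$ be a finite connected vertex-transitive graph with $n$ vertices, degree $d$ and diameter $D\geq2$. A \emph{chain on $\G$} is a doubly stochastic matrix $P$ with $P(x,y)=0$ whenever $x$ and $y$ are distinct and not adjacent. The uniform distribution $u$ is stationary for $P$, and the mixing time is
\[
\tau(P)=\min\Big\{t:\ \max_x\|P^t(x,\cdot)-u\|_{\rm TV}\leq 1/4\Big\}.
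\]
A matrix $K$ is \emph{invariant} if $K(gx,gy)=K(x,y)$ for every automorphism $g$ of $\G$. We write $\tau^\star$, $\tau^\star_{\rm rev}$ and $\tau^\star_{\rm inv}$ for the minimum of $\tau(P)$ over all chains on $\G$, over the reversible ones ($P=P^T$), and over the invariant ones.

\begin{theorem}\label{t-main}
There is an absolute constant $C$ such that every finite connected vertex-transitive graph of diameter $D\geq2$ satisfies
\[
\tau^\star\leq C D^2\log D,\qquad\qquad \tau^\star_{\rm rev}\leq CD^4 .
\]
\end{theorem}

Gerencs\'er \cite{Ger} proved that every chain on a cycle, reversible or not, has mixing time $\Omega(D^2)$. The exponent $2$ in the first bound is thus optimal. The next result shows that the symmetry has to be broken.

\begin{theorem}\label{t-inv}
For every $D\geq2$ and $k>16$ there is a vertex-transitive graph of diameter $D$, with $(2D+1)^k$ vertices, for which $\tau^\star_{\rm inv}\geq cD^2\log(k/16)$. Here $c>0$ is an absolute constant.
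\end{theorem}

For example, every vertex-transitive graph of diameter two has a reversible chain that mixes in a bounded number of steps, while on some of these graphs each invariant chain needs $\Omega(\log\log n)$ steps. The SLEM, in contrast, is always minimized by an invariant chain \cite[Theorem 2.1]{BDPX}.

\subsection{Earlier work}
Minimizing the SLEM over reversible chains is a semidefinite program \cite{BDX}. Roch \cite{Roc} and Olesker-Taylor and Zanetti \cite{OZ} related its value to vertex expansion. Lau, Tung and Wang \cite{LTW} gave bounds of the same kind for $\tau^\star$. The upper bounds in these papers pass through a spectral gap, and so they carry a factor $\log n$. On a vertex-transitive graph, the path method \cite{Bab,DSC93} gives a chain with gap of order at least $1/D^2$, hence
\begin{equation}\label{e-classical}
\tau^\star\leq\tau^\star_{\rm rev}\leq CD^2\log n .
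\end{equation}
To our knowledge this was the best general bound on $\tau^\star$. Its right side can be of order $D^3$ when the degree is bounded, and it can be arbitrarily large for fixed $D$ otherwise.

A quadratic bound is known for graphs of moderate growth \cite{DSC94,Guo}. Peres \cite{Per} asked whether the lazy simple random walk on any vertex-transitive graph mixes in $O(dD^2)$ steps. Theorem~\ref{t-main} makes no claim about that walk. It shows that the fastest chain attains the quadratic bound up to a logarithm, without the factor $d$.

Nonreversible motion is known to accelerate mixing when the state space is enlarged by lifting \cite{DHN,CLP}. Suitably initialized lifts, and time-dependent chains, can even mix in $O(D)$ steps \cite{ATS,OZ}. Our chains are time-homogeneous and have no extra states. We borrow three ideas from other settings. The first is that a random permutation inserted between the steps of a chain speeds it up \cite{CD,HSS}. In those papers the permutation adds new edges, whereas we must route it inside $\G$. The second is routing through random intermediate points \cite{Val}. The third is the schedule of \cite{HS}, in which an operation of size $2^j$ is performed once every $2^j$ steps.

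\subsection{Outline}
We reserve a fraction of order $1/D$ of the vertices for a system of directed cycles, which the chain follows at unit speed. Elsewhere it performs a slow invariant walk, and it needs about $D^2$ steps to find a cycle.

In \S\ref{s-inv} we treat invariant chains. We prove \eqref{e-classical} and Theorem~\ref{t-inv}, and construct the slow walk. In \S\ref{s-wires} we describe the random building blocks of the cycles.

In \S\ref{s-core} we build a network of cycles, the \emph{core}, on which a ride of length $O(D)$ produces entropy of order $\log n/\log D$.

In \S\ref{s-shuttles} we add independent random cycles, the \emph{shuttles}. They make the entropy of successive rides add up, from every starting vertex. Then $O(\log D)$ rides suffice, and Theorem~\ref{t-main} follows. Some open questions are collected in \S\ref{s-concl}.

\section{Invariant chains}\label{s-inv}
Measures are row vectors, and inequalities between vectors or matrices are entrywise. We write $|\mu|$ for total mass and $\|\cdot\|$ for the Euclidean or spectral norm. The letters $C$ and $c$ denote positive absolute constants. By transitivity, an invariant stochastic matrix is doubly stochastic.

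Let $\beta(r)$ be the size of a ball of radius $r$, and let $A_r$ be the symmetric stochastic matrix that averages over these balls. A \emph{random geodesic} between two vertices is a uniformly chosen shortest path. To speak of the $i$th vertex of a random path, we pad the path by repeating its last vertex.

Put $m=\log n$. Since $n\leq\beta(r)^{\lceil D/r\rceil}$, we have
\begin{equation}\label{e-radius}
\min\{r:\beta(r)\geq e^a\}\leq 1+2Da/m,\qquad 0<a\leq m .
\end{equation}

\subsection{The spectral bound}
\begin{lemma}\label{l-paths}
For $1\leq r\leq D$ there is a reversible invariant chain $Q_r$ on $\G$ such that, for all $f$,
\[
\|f-A_rf\|^2\leq\sum_{x,y}A_r(x,y)(f(x)-f(y))^2\leq 2r^2\langle f,(I-Q_r)f\rangle .
\]
\end{lemma}
\begin{proof}
The first inequality is Jensen's. For the second, take a uniform vertex, a uniform point in the ball of radius $r$ around it, and a random geodesic between them, padded to $r$ steps. Let $Q_r/n$ be the law of a uniformly chosen step, with a random orientation. Now apply the Cauchy--Schwarz inequality along the geodesic.
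\end{proof}

The case $r=D$ shows that $Q_D$ has spectral gap at least $1/D^2$. The chain $(I+Q_D)/2$ then gives~\eqref{e-classical}.

\subsection{Strong products of cycles}
\begin{proof}[Proof of Theorem~\ref{t-inv}]
Let $q=2D+1$. Join two distinct points of $\mathbf Z_q^k$ if they differ by $0$ or $\pm1$ in each coordinate. This graph has diameter $D$, and translations and sign changes of coordinates are automorphisms. An invariant chain $X_t$ therefore has i.i.d.\ increments in $\{-1,0,1\}^k$. Given the supports of the increments, their signs are independent and uniform.

Start at $0$, and put $a=\cos(2\pi/q)>0$ and $\Phi(x)=\sum_i\cos(2\pi x_i/q)$. Given the supports, $\Phi(X_t)$ has mean at least $ka^t$ and variance at most $k$. Under $u$, the function $\Phi$ has mean zero and variance at most $k$. By Chebyshev's inequality, the total variation distance at time $t$ is at least $1-8/(ka^{2t})$. This is at least $1/2$ while $ka^{2t}\geq16$. Finally, $\log(1/a)\leq C/D^2$.
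\end{proof}

\subsection{A background walk}
By \eqref{e-classical}, it suffices to prove Theorem~\ref{t-main} when $n$ is large and
\[
n\geq D^{10000}.
\]
We assume both from now on. Put
\[
\Lambda=\max\{d,\,D^{1000}\}.
\]
We call $\G$ \emph{dense} if $\Lambda=d$, and \emph{sparse} otherwise. From $n\leq(d+1)^D$ we get
\begin{equation}\label{e-sizes}
\Lambda\leq n,\qquad D\leq\Lambda^{1/1000},\qquad m\leq2D\log\Lambda .
\end{equation}
The notation $o(\cdot)$ refers to $n\to\infty$, uniformly in $\G$. In this limit $\Lambda\to\infty$, and in the sparse case $D\to\infty$ as well.

Two small parameters $\theta$ and $\eta$ will appear, and will eventually be fixed as absolute constants. The constants $C$ and $c$ never depend on them. A constant $C_\theta$ may depend on $\theta$, and the meaning of ``$n$ large'' may depend on both.

We need one result on volume growth, due to Tessera and Tointon \cite[Corollary 1.5]{TT}. For each positive integer $k$ there is $C_k$ with the following property. If a vertex-transitive graph has $\beta(r)\leq r^{k+1}/C_k$ for some $r\geq C_k$, then $\beta(r')\leq C_k(r'/r)^k\beta(r)$ for all $r'\geq r$. Taking $k=9999$ and $r'=D$ gives
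\begin{equation}\label{e-growth}
\beta(r)\geq c\,r^{10000},\qquad 1\leq r\leq D .
\end{equation}

\begin{lemma}\label{l-heat}
There is a reversible invariant chain $Q$ on $\G$ with the following properties. For any fixed $a$ and large $n$, the entries of $Q^j$ are at most $Cj^{-10}$ for $1\leq j\leq aD$, where $C$ does not depend on $a$. They are at most $1/\Lambda$ for all $j\geq D$, and in the dense case for all $j\geq1$.
\end{lemma}
\begin{proof}
In the dense case take the simple random walk. In the sparse case we use Nash's argument, as in \cite{DSC96}. Define
\[
I-Q=\frac12\sum_{r=1}^D\frac{I-Q_r}{r(r+1)} .
\]
Then $Q$ is positive semidefinite, and Lemma~\ref{l-paths} gives $\|f-A_rf\|^2\leq8r^4\langle f,(I-Q)f\rangle$. Let $f$ be a column of $Q^j$ and put $v_j=\|f\|^2$. We have $\langle f,(I-Q)f\rangle\leq v_j-v_{j+1}$ and $\|A_rf\|^2\leq1/\beta(r)$. Hence $v_j\leq16r^4(v_j-v_{j+1})+2/\beta(r)$, and so
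\[
v_j\leq 2/\beta(r)+\exp(-j/16r^4).
\]
With $r=\lceil j^{1/5}\rceil$ and \eqref{e-growth}, we get $v_j\leq Cj^{-2000}$ for $1\leq j\leq D^5$. The entries of $Q^{2j}$, and of all higher powers, are at most $v_j$.
\end{proof}

For vertex sets $U$ and $U'$ let
\[
G_J(U,U')=\sum_{j=0}^J\ \sum_{x\in U,\,y\in U'}Q^j(x,y).
\]
Note that $G_J(U,U')\geq|U\cap U'|$. Let $e_J(x,U)$ be the probability that the $Q$-walk from $x$ avoids $U$ at times $1,\ldots,J$. We always have $J\leq C_\theta D$.

\begin{lemma}\label{l-cap}
There is an absolute constant $c_0>0$ such that, for every geodesic $\gamma$, vertex $x$ and set $U$,
\begin{align}
G_J(x,\gamma)&\leq C(1+{\rm dist}(x,\gamma))^{-2},\label{e-green}\\
\sum_{y\in\gamma}e_J(y,U)&\geq c_0|\gamma|-G_J(\gamma,U\setminus\gamma).\label{e-cap}
\end{align}
\end{lemma}
\begin{proof}
A geodesic has at most $2j+1$ vertices in a ball of radius $j$. Thus $Q^j(x,\gamma)\leq Cj^{-9}$, which gives \eqref{e-green}. It also gives a constant $j_0$ such that the walk from $x\in\gamma$ avoids $\gamma$ during $(j_0,j_0+J]$ with probability at least $1/2$. Splitting by the last visit to $\gamma$ up to time $j_0$, we get
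\[
\frac12\leq\sum_{j\leq j_0}\sum_{y\in\gamma}Q^j(x,y)\,e_J(y,\gamma).
\]
Summing over $x\in\gamma$ proves \eqref{e-cap} for $U=\gamma$. A union bound gives the general case.
\end{proof}

\section{Random wires}\label{s-wires}

\subsection{Pieces and connectors}
Let $r$ be the least radius with $\beta(r)\geq\Lambda$. In the dense case $r=1$, and we put $r'=0$. In the sparse case $r\leq CD^{1/10}$ by \eqref{e-growth}, and we put $r'=r+1$.

A \emph{piece} is the following random subgraph. It is \emph{short} if $\ell=1$ and \emph{long} if $\ell=\lceil D/2\rceil$.
\begin{itemize}
\item Its \emph{spine} is a uniformly chosen oriented geodesic with $\ell+2r'$ vertices. The middle $\ell$ vertices form the \emph{trunk}.
\item At each end of the spine we choose two independent uniform points in the ball of radius $r$. These are the two \emph{entrance ports} and the two \emph{exit ports}.
\item At each end we independently choose a uniform shortest-path tree of $\G$ that is rooted there and contains the spine. The \emph{leg} of a port is its path to the root in this tree.
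\end{itemize}
For a port $p$, the \emph{rest} of the piece consists of the spine and the other three legs. We record three facts.
\begin{itemize}
\item[(P1)] Each vertex of a piece is uniformly distributed. Given the position of a port, each vertex of the rest takes any value with probability at most $1/\Lambda$. Indeed, its conditional law is a row of $A_rK$ for some invariant stochastic matrix $K$.
\item[(P2)] The spine, together with any legs whose ports lie outside their rest, is a tree. In this tree every path from an entrance port to an exit port contains the trunk. In the sparse case this holds because the two balls are disjoint and miss the trunk. In the dense case the legs are pendant edges.
\item[(P3)] A long piece with trunk $\gamma$ and vertex set $Z$ has $G_J(\gamma,Z\setminus\gamma)=o(D)$. In the dense case the left side is at most $4DJ/\Lambda$. In the sparse case it is $O(1)$ by \eqref{e-green}, since $Z\setminus\gamma$ is a union of six geodesics at distance at least $\min\{i,\ell+1-i\}$ from the $i$th vertex of $\gamma$.
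\end{itemize}

A \emph{connector} is a walk from an exit port $p$ of one piece to an entrance port $q$ of another. A \emph{closing connector} has two \emph{halves}, which are random geodesics from $p$ and from $q$ to a new uniform vertex.

Consider a family of pieces and connectors, with at most one connector at each port. We call it \emph{clean} if the pieces are pairwise disjoint, the connectors are pairwise disjoint, and each connector from $p$ to $q$ avoids the rest of $p$, the rest of $q$, and all other pieces. In a clean family, replace each connector by a shortest path within it from the leg of $p$ to the leg of $q$. Extend this path through the two trees of (P2) to the trunks. We obtain a directed path, called a \emph{link}, from the end of one trunk to the start of the next. Away from the trunks, two links meet only in a common initial segment (if they leave the same trunk) or a common final segment (if they enter the same trunk).

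We check cleanliness with the following observation. If $x$ and $y$ are random vertices, and the law of $y$ given $x$ has all atoms at most $\delta$, then
\begin{equation}\label{e-sep}
\E\,G_J(x,y)\leq(J+1)\delta .
\end{equation}
For independent uniform vertices, $\delta=1/n$. Now say that a path is \emph{grown} from a port $p$ if, given the piece and any other such paths, its law depends only on the position of $p$ and is equivariant under automorphisms. Let $x$ lie on a path grown from $p$. By (P1) we can take $\delta=1/\Lambda$ when $y$ lies in the rest of $p$, or on a path grown from another port of the same piece.

\subsection{Chains with wires}\label{s-rules}
All our chains have the form
\[
P=(1-\epsilon)W+\epsilon Q,\qquad \epsilon\in\{1/D,\,1/D^2\},
\]
where $W$ is a chain on $\G$ that equals the identity outside a set $U$ of \emph{wire vertices}. Each step is a \emph{$Q$-step} with probability $\epsilon$, and a \emph{$W$-step} otherwise.

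A \emph{rule} of duration $t$ is a stopping time bounded by $t$, together with a decision at that time to accept or reject. Its \emph{kernel} $K(x,y)$ is the probability of accepting at $y$ after starting at $x$. Since $K\leq\sum_{j\leq t}P^j$, the column sums of $K$ are at most $t+1$.

An \emph{attempt} starts at a stopping time. It fails and ends as soon as a $Q$-step lands in $U$. It succeeds and ends once $D$ $Q$-steps have landed outside $U$. A measure $\mu$ is \emph{$\zeta$-smooth} if $\mu\leq\zeta|\mu|\,\nu Q^D$ for some probability vector $\nu$. This property is preserved by nonnegative combinations.

\begin{lemma}\label{l-attempt}
Suppose that, from every vertex, three consecutive attempts include a success with probability at least $c$. Then there is a rule of duration $CD/\epsilon$ whose rows are $C$-smooth and have mass at least $c/2$.
\end{lemma}
\begin{proof}
Accept at the first success. The three attempts take expected time at most $3D/\epsilon$, so a cutoff at time $CD/\epsilon$ loses mass at most $c/2$. As $W$ is the identity outside $U$, the successful outcomes of one attempt have law at most $\nu Q^D$. Here $\nu$ is the law of the position just before its first $Q$-step.
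\end{proof}

\subsection{Concentration inequalities}
We use the Chernoff bound in two forms, for random variables $0\leq Y_i\leq\xi$. If their successive conditional means sum to at most $\mu$, then $\Prob(\sum Y_i\geq2\mu)\leq e^{-\mu/3\xi}$. If they are independent and their means sum to $\mu$, then $\Prob(\sum Y_i\leq0.9\mu)\leq e^{-\mu/200\xi}$. In every application $\mu/\xi\geq\Lambda^{1/5}$. By \eqref{e-sizes} the failure probability is then below $n^{-10}$, and we take union bounds without further comment.

We also use the matrix Bernstein inequality \cite[Theorem 1.6]{Tro}. It says that independent centered $n\times n$ matrices $X_i$, with $\|X_i\|\leq\xi$ and with $\|\sum\E X_iX_i^T\|$ and $\|\sum\E X_i^TX_i\|$ at most $v$, satisfy
\[
\Prob\Big(\big\|\sum X_i\big\|\geq z\Big)\leq2n\exp\Big(\frac{-z^2}{2v+2\xi z/3}\Big).
\]
Let $Y_i$ be independent nonnegative matrices with row and column sums at most $\xi$. Suppose that $\sum\E Y_i$ has row and column sums at most $B$. Then $\|Y_i\|\leq\xi$, and both $\sum\E Y_iY_i^T$ and $\sum\E Y_i^TY_i$ have row sums at most $\xi B$. Hence, with probability $1-o(1)$,
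\begin{equation}\label{e-bernstein}
\Big\|\sum(Y_i-\E Y_i)\Big\|\leq C\big(\sqrt{\xi Bm}+\xi m\big).
\end{equation}

\section{The core}\label{s-core}
Let $\theta>0$, and let $K^*$ be an invariant stochastic matrix with entries at most $1/\Lambda$. Consider a chain $W_0$ on $\G$ that equals the identity outside a set $N$, and put $P_0=(1-\epsilon)W_0+\epsilon Q$. We call $(W_0,N)$ a \emph{core with gain $h$} for $(\theta,K^*)$ if the following hold.
\begin{itemize}
\item[(C1)] $K^*(x,N)\leq C\theta/D$ for every $x$.
\item[(C2)] An attempt of $P_0$ from any vertex of $N$ succeeds with probability at least $c$.
\item[(C3)] $P_0$ has a rule of duration $C_\theta D/\epsilon$ whose kernel $T_0$ has entries at most $e^{-h}$ and satisfies $|uT_0|\geq c$.
\end{itemize}
The \emph{empty core}, $N=\emptyset$, has gain $\log\Lambda$ for either value of $\epsilon$. Its rule accepts at the $D$th $Q$-step, provided this occurs by time $2D/\epsilon$. In this section we obtain a larger gain.

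\begin{proposition}\label{p-core}
There is an absolute constant $C_*$ with the following property. Let $\epsilon=1/D$ and $m\geq C_*\log D\log\Lambda$. For every small $\theta$, large $n$, and $K^*$ as above, there is a core with gain $h\geq\max\{c\,m/\log D,\ \log\Lambda\}$.
\end{proposition}

\subsection{Layered networks}
Put $b=4$ in the sparse case and $b=\Lambda$ in the dense case. In both cases $\log b\leq\log\Lambda\leq C\log b\log D$. Let $\langle l\rangle$ be the largest power of two that divides $l$. Choose large constants $C_0$, $C_1$, $C_*$, in this order, and set
\[
s=\Big\lfloor\frac{m}{C_1\log b\,\log D}\Big\rfloor,\qquad
k_l=C_0(\langle l\rangle+\log D),\qquad
R_l=\min\{R:\beta(R)\geq\Lambda b^{2k_l+2}\}
\]
for $1\leq l<s$. The choice of constants ensures that $s\geq10$ and $\Lambda b^{2k_l+2}\leq n$, so $R_l$ exists. Also $R_l\geq r$, and $s\leq CD$ by \eqref{e-sizes}. Since $\sum_{l<s}\langle l\rangle\leq s(1+\log_2s)$, the bound \eqref{e-radius} gives
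\begin{equation}\label{e-length}
\sum_{l<s}R_l\leq s+C\,\frac{D\log b}{m}\,s\log D\leq CD .
\end{equation}

Let $M=\lceil n/\sqrt\Lambda\,\rceil$ and $\Delta=\lceil\Lambda^{1/20}\rceil$. A \emph{network} is built in four steps.
\begin{enumerate}
\item Take $s$ \emph{layers} of $M$ independent pieces each. The pieces are long in layer $1$ and short in the other layers.
\item For each \emph{gap} $l<s$, consider the pairs formed by an exit port in layer $l$ and an entrance port in layer $l+1$ at distance at most $R_l$. Independently, make each such pair a \emph{candidate} with probability
\[
\rho_l=\frac{\Delta n}{2M\beta(R_l)}\leq\Delta\Lambda^{-1/2}b^{-2k_l-2},
\]
and join it by a random geodesic. In each gap choose a uniformly random maximum matching of the ports by candidates. The matched candidates are connectors.
\item In each piece, pair the $i$th entrance port with the $i$th exit port, for $i=1,2$. From an entrance port in layer $1$, follow these pairings and the connectors. If an exit port in layer $s$ is reached, join it to the starting port by a closing connector. The resulting circuit is a \emph{rail}.
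\item In the dense case only, join two pieces of the same layer $l$, where $1<l<s$, by a \emph{rung} if their trunks are adjacent in $\G$. The number of rungs at such a piece is binomial with mean $\bar d=(M-1)d/n=(1+o(1))\sqrt\Lambda$. The piece is \emph{irregular} if this number is outside $[\bar d/2,2\bar d]$.
\end{enumerate}
Let $Z$ be the union of the pieces and connectors. Its law is invariant under automorphisms. By \eqref{e-length}, $|Z|\leq CDM$, and the pieces and connectors of one rail have at most $CD$ vertices.

Let $H$ be the graph on the pieces whose edges are the matched candidates and the rungs with no irregular end. Its degrees are at most $b$. Let $H_{\leq l}$ and $H_{>l}$ be its restrictions to the indicated layers. The following objects are \emph{faulty}:
\begin{itemize}
\item[(F1)] an irregular piece, and a piece joined to one by a rung;
\item[(F2)] a connector $(p,q)$ in gap $l$ for which there is another candidate $(p',q')$ in gap $l$ such that the pieces of $p,p'$ are within distance $k_l$ in $H_{\leq l}$, and those of $q,q'$ are within distance $k_l$ in $H_{>l}$;
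\item[(F3)] a piece or connector that takes part in a violation of cleanliness.
\end{itemize}

\begin{lemma}\label{l-network}
The expected number of rails with no faulty piece or connector is $(2-o(1))M$. Moreover, $\E\sum_\gamma G_J(\gamma,Z\setminus\gamma)=o(MD)$, where $\gamma$ ranges over the trunks in layer $1$.
\end{lemma}
\begin{proof}
Two given ports on opposite sides of a gap form a candidate with probability $\Delta/2M$. Given the position of a port, its number of candidates is a sum of independent variables in $\{0,1,2\}$ with total mean $\Delta$. Its expected excess over $\Delta$ is therefore at most $\sqrt{2\Delta}$. Delete the excess candidates and apply K\H onig's edge coloring theorem. This gives a matching of expected size at least $2M-CM/\sqrt\Delta$. Since $s=o(\sqrt\Delta)$, the expected number of rails is $(2-o(1))M$.

Each object lies on at most two rails, so it remains to count faults. By the Chernoff bound, a piece is irregular with probability at most $2e^{-c\bar d}$. The expected number of faults (F1) is thus $o(M)$.

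For (F2), condition on all pieces and on all gaps other than $l$. This determines $H_{\leq l}$ and $H_{>l}$. A given pair $(p,q)$ has at most $4b^{2k_l+2}$ possible partners $(p',q')$. Each of them is a candidate with probability at most $\rho_l$, independently of $(p,q)$. The expected number of these faults is at most $s\cdot2M\Delta\cdot4\Delta\Lambda^{-1/2}=o(M)$.

For (F3), we sum $G_J$ over the pairs that must be disjoint. To remove the dependence on the matchings, we include all candidates. We also include a half connector, to its own uniform vertex, at every entrance port of layer $1$ and every exit port of layer $s$. This can only increase the expectation, because the two halves of one closing connector need not be disjoint. We omit pairs of candidates with a common port, which are never both matched. We also omit pairs joining the same two pieces, which are covered by (F2).

Fix a remaining pair, and condition on the presence of the candidates in it. If its two members involve no common piece, they are independent and their vertices are uniform. The expected number of such pairs is at most $C(sM\Delta)^2$. Otherwise they involve exactly one common piece. The conditioning does not change the law of that piece, and the paths in question are grown from distinct ports of it. So \eqref{e-sep} applies with $\delta=1/\Lambda$, both to two paths and to a path and the rest of its port. The expected number of such pairs is at most $CsM\Delta^2$. Each object has at most $CD$ vertices, so the expected sum is at most
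\[
CD^2(J+1)\Big(\frac{(sM\Delta)^2}{n}+\frac{sM\Delta^2}{\Lambda}\Big)\leq C_\theta D^5\Delta^2\Lambda^{-1/2}M=o(M).
\]
This bounds the number of violations. Together with (P3), it also proves the second assertion.
\end{proof}

\subsection{Superposition}
Take $L=\lceil\theta n/(D^2M)\rceil$ independent networks, so that $LM=(1+o(1))\theta n/D^2$. Let $Z^*$ be the union of their vertex sets. By invariance, each vertex lies in $Z^*$ with probability at most $C\theta/D$. Let $\kappa$ be a small absolute constant, assume $\theta\leq\kappa$, and put $J=\lceil\kappa D/\theta\rceil\geq D$.

We \emph{keep} a rail if it has no fault, its pieces and connectors miss the other networks, and its trunk $\gamma$ in layer $1$ satisfies
\begin{equation}\label{e-keep}
G_J(\gamma,Z^*\setminus\gamma)\leq c_0|\gamma|/2 .
\end{equation}
A rail meets another network with probability at most $C\theta$. The other networks contribute at most $C\kappa|\gamma|$ to the expectation of the left side of \eqref{e-keep}. By Lemma~\ref{l-network}, the expected fraction of the $2LM$ possible rails that are not kept is at most $C\kappa+o(1)$. Fix $\kappa$ so that this is below $1/100$. Then, with probability at least $0.9$, we keep at least $1.8LM$ rails.

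\begin{lemma}\label{l-sparse}
With probability $1-o(1)$, we have $K^*(x,Z^*)\leq C\theta/D$ for all $x$.
\end{lemma}
\begin{proof}
Fix $x$, and call $K^*(x,U)$ the mass of a set $U$. Each piece or connector has mass at most $CD/\Lambda$. We first show that a single network has mass at most $\Lambda^{-1/4}$. Its pieces are independent, with expected total mass at most $CDM/n\leq\Lambda^{-1/3}$. By the Chernoff bound their total mass is at most $2\Lambda^{-1/3}$.

Consider a gap $l$. Take a random geodesic from $y$ to a uniform point within distance $R_l$, padded to $D+1$ vertices. Let $K(y,\cdot)$ be the law of a uniformly chosen one of these vertices. The matrix $K^*K^T$ is stochastic, with entries at most $1/\Lambda$. The Chernoff bound gives $\sum_p(K^*K^T)(x,p)\leq4M/n$, where $p$ ranges over the exit ports of layer $l$.

Now condition on layer $l$. For each piece in layer $l+1$, take the total mass of the candidates ending there, truncated at $CD/\Lambda$. These variables are independent, and their sum bounds the mass of the connectors in the gap. Their means sum to at most $\Delta(D+1)\cdot4M/n\leq\Lambda^{-1/3}$. So these connectors have mass at most $2\Lambda^{-1/3}$. The closing connectors are independent given everything else, and the same argument applies to them with radius $D$.

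The network thus has mass at most $2(s+1)\Lambda^{-1/3}\leq\Lambda^{-1/4}$. Finally, apply the Chernoff bound to the masses of the $L$ networks, truncated at $\Lambda^{-1/4}$. Their means sum to at most $C\theta/D$.
\end{proof}

\subsection{The chain on the core}
\begin{proof}[Proof of Proposition~\ref{p-core}]
Fix an outcome with at least $1.8LM$ kept rails for which Lemma~\ref{l-sparse} holds. The pieces and connectors of the kept rails form a clean family, so each kept rail becomes a directed cycle of trunks and links. Let $N$ be the union of these cycles. Then (C1) holds, and each vertex is on at most two cycles.

For $x\neq y$, let $W_0(x,y)$ be $1/4$ times the number of cycles that step from $x$ to $y$. In the dense case, add $1/(4\bar d)$ if $x$ and $y$ are the trunks of two kept pieces joined by a rung. At each vertex the off-diagonal row and column sums are equal and at most one. Filling in the diagonal gives a chain $W_0$ on $\G$.

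From any vertex of $N$, the $W_0$-walk moves forward along a rail with probability at least $1/4$. Rungs do not change the layer, and every link in gap $l$ has length at most $CR_l$. By \eqref{e-length}, the walk makes two full turns through the layers in expected time at most $CD$.

\medskip\noindent\emph{Escape.} By \eqref{e-cap} and \eqref{e-keep}, each kept trunk $\gamma$ in layer $1$ satisfies
\begin{equation}\label{e-trunk}
\sum_{y\in\gamma}e_J(y,N)\geq c_0D/4 .
\end{equation}
Start in $N$, and let $\sigma$ be the first time at which the $W_0$-walk has traversed a whole trunk in layer $1$. The chain $P_0$ takes its first $Q$-step after exactly $i$ steps of this walk with probability $\epsilon(1-\epsilon)^i$. An attempt therefore succeeds with probability at least $\epsilon\,\E(1-\epsilon)^\sigma\,c_0D/4$. By Jensen's inequality this is at least $c$, which proves (C2).

\medskip\noindent\emph{Most rides branch often.} A \emph{ride} is a $W_0$-walk from a trunk in layer $1$ until it reaches a trunk in layer $s$. Start a ride at the trunk of a uniformly chosen kept rail. We claim that the link used in each gap belongs to a uniformly chosen kept rail. This is clear for the first gap. Suppose the arrivals in a layer are proportional to the number of rails at each piece. Since the rung weights are symmetric, the expected time spent at each kept trunk of that layer is then the same. Hence all outgoing links are equally likely, and the claim follows by induction.

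For $1<l<s$, say that the ride \emph{branches} in layer $l$ if its piece there carries two kept rails (sparse case), or if it takes a rung there (dense case). In the sparse case at most $0.2LM$ kept rails are alone in their piece, so the ride branches with probability at least $8/9$. In the dense case at least $0.9LM$ pieces of the layer are kept. By (F1), the number of ordered pairs of them joined by a rung is at least
\[
0.9LM\cdot\bar d/2-0.1LM\cdot2\bar d=LM\bar d/4 .
\]
The ride arrives at each kept piece with probability at least $1/(2LM)$, so it branches with probability at least $1/32$. In both cases it follows that, with probability at least $1/64$, the ride branches in at least $(s-2)/64\geq s/100$ layers.

Call a ride \emph{tame} if, for every $k$, it takes at most $C_0(k+\log D)/20$ rungs in any $k$ consecutive layers. This is automatic in the sparse case. In the dense case, given the past, the ride takes $i$ or more rungs in a layer with probability at most $(2/3)^i$. So the number of rungs in $k$ given layers exceeds $z$ with probability at most $e^{k-z/4}$. Here $s\leq3D$ by \eqref{e-sizes}. A union bound shows that, if $C_0$ is large, the ride is tame with probability at least $1-1/128$.

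A ride is \emph{good} if it is tame, branches in at least $s/100$ layers, and lasts at most $CD$ steps. For a suitable $C$, our ride is good with probability at least $1/256$.

\medskip\noindent\emph{Good rides spread out.} We show that two tame rides with the same first and last pieces use the same links. If not, take a maximal interval of consecutive gaps in each of which their links differ, say gaps $i,\ldots,i+k-1$. By maximality, the rides visit a common piece in layer $i$ and a common piece in layer $i+k$. The interval contains a gap $l$ with $\langle l\rangle\geq k/2$. In layers $i,\ldots,i+k$, each ride traverses at most
\[
k+C_0(k+1+\log D)/20\leq k_l/2
\]
edges of $H$. Their connectors in gap $l$ are therefore faulty by (F2), a contradiction.

Thus the links of a good ride are determined by its first and last pieces. In the sparse case each branching halves the probability of following these links. A ride from a given piece is then good and ends at a given trunk with probability at most $2^{-s/100}$. In the dense case, given the past, the probability of branching in a layer and then leaving by a prescribed link is at most $\sum_{i\geq0}(2/3)^i/\bar d=3/\bar d$. Summing over the possible sets of branching layers gives the bound $2^s(3/\bar d)^{s/100}$. In both cases the probability is at most $e^{-h}$, where
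\[
h=cs\log b\geq c\,m/\log D .
\]
If $C_*$ is large, then also $h\geq\log\Lambda$.

\medskip\noindent\emph{The rule.} Start $P_0$ from $u$. By symmetry of $Q$, the probability that it starts outside $N$ and first enters $N$ at $y$, on its $j$th $Q$-step, is $e_j(y,N)/n$. We require $j\leq J$, and that the entry occur by time $2J/\epsilon$. The latter costs at most a factor $2$. By \eqref{e-trunk}, each kept trunk in layer $1$ is entered in this way with probability at least $c_0JD/(8n)\geq c/(LM)$.

We accept if the entry is followed by a good ride with no $Q$-step. Avoiding $Q$-steps costs only a factor $(1-1/D)^{CD}\geq c$. The kernel $T_0$ of this rule has $|uT_0|\geq c$ and entries at most $e^{-h}$, which proves (C3).
\end{proof}

\section{Shuttles}\label{s-shuttles}
A core produces entropy only on average over the starting point, and nothing so far prevents successive rides from covering the same ground. The next proposition deals with both problems.

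\begin{proposition}\label{p-mix}
Let $h\geq\log\Lambda$. Suppose that a core with gain $h$ exists for every small $\theta$, large $n$, and every $K^*$. Then, for large $n$, there is a chain $P$ on $\G$ with
\[
\tau(P)\leq C\,\frac D\epsilon\Big(1+\frac mh\Big).
\]
If $\epsilon=1/D^2$ and the core is empty, then $P$ is reversible.
\end{proposition}

\subsection{Construction of the chain}
A \emph{shuttle} consists of two independent long pieces, with trunks $\gamma$ and $\gamma'$, joined into a circuit by two closing connectors. Its vertex set $Z$ has size at most $CD$. The bound \eqref{e-sep} applies with $\delta\leq1/\Lambda$ to every pair that must be disjoint. Together with (P3), this gives
\begin{equation}\label{e-shuttle}
\Prob(\mbox{not clean})=o(1),\qquad \E\,G_{4D}(\gamma,Z\setminus\gamma)=\E\,G_{4D}(\gamma',Z\setminus\gamma')=o(D).
\end{equation}

Fix a core $(W_0,N)$. The matrix $K^*$ for it is specified in the proof of Lemma~\ref{l-mass}, and depends only on the law of a shuttle. Take $n_1=\lceil\eta n/D^2\rceil$ independent shuttles, and put $U_i=N\cup\bigcup_{j\neq i}Z_j$. We \emph{keep} shuttle $i$ if it is clean, $Z_i\cap U_i=\emptyset$, and
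\begin{equation}\label{e-keep2}
G_D\big(\gamma_i',(U_i\cup Z_i)\setminus\gamma_i'\big)\leq c_0|\gamma_i'|/2 .
\end{equation}
The kept shuttles give disjoint cycles of length at most $CD$, each containing its two trunks.

Let $W$ agree with $W_0$ outside these cycles. On each cycle, let it be the rotation by one step if $\epsilon=1/D$, and the lazy simple random walk if $\epsilon=1/D^2$. Our chain is
\[
P=(1-\epsilon)W+\epsilon Q .
\]
It is reversible if $\epsilon=1/D^2$ and the core is empty. For either $\epsilon$ there is an integer constant $C_2$ such that any $x,y$ on the same kept cycle satisfy
\begin{equation}\label{e-ride}
\sum_{a\leq C_2/\epsilon}\epsilon(1-\epsilon)^aW^a(x,y)\geq c/D .
\end{equation}

\begin{lemma}\label{l-F}
The chain $P$ has a rule of duration $CD/\epsilon$ whose kernel $F$ has $C$-smooth rows of mass at least $c$.
\end{lemma}
\begin{proof}
An attempt from a kept cycle succeeds with probability at least $c$, by \eqref{e-ride}, \eqref{e-keep2} and \eqref{e-cap}. The chains $P$ and $P_0$ agree until a kept cycle is hit. So by (C2), an attempt from $N$ either succeeds or ends on a kept cycle with probability at least $c$. Every failed attempt ends in $N$ or on a kept cycle. Now apply Lemma~\ref{l-attempt}.
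\end{proof}

By (C2), Lemma~\ref{l-attempt} also applies to $P_0$. Let $T$ be the kernel of the rule $T_0$ followed by this rule for $P_0$. It does not depend on the shuttles, and its duration is $C_\theta D/\epsilon$. Its rows are $C$-smooth, and
\begin{equation}\label{e-T}
|uT|\geq c,\qquad T(x,y)\leq CD^3e^{-h},\qquad \sum_xT(x,y)\leq C_\theta D^3 .
\end{equation}
Let $T'\leq T$ be the contribution of the trajectories that avoid $\bigcup_iZ_i\setminus N$. This is the kernel of a rule for $P$.

\subsection{Journeys}
A \emph{journey} on shuttle $i$ is a pair of $Q$-paths $x_0,\ldots,x_k$ and $y_0,\ldots,y_{j-k}$ with
\[
D\leq k\leq2D,\qquad 4D\leq j\leq4D+\sqrt D .
\]
We require that the first path visit $\gamma_i$ exactly at time $k$, and that the second visit $\gamma_i'$ exactly at time $0$. The journey starts at $x_0$ and ends at $y_{j-k}$. Its \emph{weight} is $c_2D^{-3/2}$ times the product of its $j$ transition probabilities, where $c_2$ is a small constant. It is \emph{open} if the shuttle is kept and both paths avoid $U_i\cup Z_i$, apart from $x_k$ and $y_0$.

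Let $S_i(x,y)$ be the total weight of the journeys on shuttle $i$ from $x$ to $y$. Put $S=\sum_iS_i$, and let $S'\leq S$ be the contribution of the open journeys.

\begin{lemma}\label{l-journey}
If $c_2$ is small, then $S'\leq P^t$ for $t=(4D+C_2)/\epsilon$.
\end{lemma}
\begin{proof}
Fix an open journey. Consider the event that the $Q$-steps up to time $t$ are exactly those of the journey, and that $a$ steps are spent on the shuttle. The remaining $W$-steps do not move the chain, and they can be distributed freely among $j$ slots. The probability of the event is the product of the transition probabilities of the journey, multiplied by
\[
W^a(x_k,y_0)\binom{t-a-1}{j-1}\epsilon^j(1-\epsilon)^{t-j}
=\epsilon(1-\epsilon)^aW^a(x_k,y_0)\,\Prob\big({\rm Bin}(t-a-1,\epsilon)=j-1\big).
\]
For $a\leq C_2/\epsilon$ this binomial has mean $4D+O(1)$, and the last factor is at least $c/\sqrt D$. Now sum over $a$ and use \eqref{e-ride}. Different open journeys give disjoint events.
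\end{proof}

By symmetry of $Q$, the admissible first paths of length $k$ have total probability $\sum_{x\in\gamma_i}e_k(x,\gamma_i)$, summed over all starting points. This lies between $c_0D/2$ and $D$. Those with a given starting point contribute at most $D/\Lambda$. The same statements hold for second paths and their end points. Consequently:
\begin{itemize}
\item[(S1)] The sum of the entries of $S_i$ is between $cD^2$ and $CD^2$. Its row and column sums are at most $CD^2/\Lambda$, and $S_i(x,y)\leq C|S_i(x,\cdot)|/\Lambda$.
\item[(S2)] $\E S_i=w\Pi$, where $\Pi=(1/n)\ones\ones^T$ and $cD^2/n\leq w\leq CD^2/n$. This holds because $\gamma_i$ and $\gamma_i'$ are independent and have invariant laws.
\end{itemize}
Put $\alpha=n_1w$, so that $c\eta\leq\alpha\leq C\eta$ and $\E S=\alpha\Pi$.

\begin{lemma}\label{l-norm}
With probability $1-o(1)$,
\[
\|S-\alpha\Pi\|\leq\Lambda^{-1/4},\qquad \|T(S-\alpha\Pi)T\|\leq e^{-h/4}.
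\]
\end{lemma}
\begin{proof}
Apply \eqref{e-bernstein} to the matrices $S_i$, with $\xi=CD^2/\Lambda$ and $B=\alpha$. By (S1) and \eqref{e-T}, we can also apply it to the matrices $TS_iT$, with $\xi=C_\theta D^8e^{-h}$ and $B=C_\theta D^6$. The claims follow from \eqref{e-sizes} and $e^h\geq\Lambda$.
\end{proof}

\begin{lemma}\label{l-mass}
Let $\zeta$ be a constant. Choose $\theta$ small in terms of $\zeta$, and then $\eta$ small in terms of $\theta$. With probability $1-o(1)$, every $\zeta$-smooth measure $\mu$ satisfies
\[
|\mu S'|\geq0.8\,\alpha|\mu|,\qquad |\mu S'T'|\geq\tfrac12|\mu ST|\geq c\,\alpha|\mu| .
\]
\end{lemma}
\begin{proof}
By (S1), (S2), \eqref{e-T} and the Chernoff bound, all row sums of $S$ are at least $0.9\alpha$, and all row sums of $ST$ are at least $c\alpha$. We have
\[
ST-S'T'=S(T-T')+(S-S')T'
\]
and $\mu\leq\zeta|\mu|\nu Q^D$. It therefore suffices to prove that, for every $x$,
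\begin{equation}\label{e-loss}
|\delta_xQ^D(S-S')|+|\delta_xQ^DS(T-T')|\leq(C\theta+C_\theta\eta)\,\alpha .
\end{equation}

Let $\psi(y,U)$ be the probability that $P_0$, started at $y$, visits $U\setminus N$ within the duration of $T$. Then $|(T-T')(y,\cdot)|\leq\psi(y,Z_i)+\psi(y,U_i)$ for each $i$. A vertex outside $N$ can be entered only by a $Q$-step, so stationarity gives
\begin{equation}\label{e-psi}
\sum_y\psi(y,U)\leq C_\theta D\,|U\setminus N| .
\end{equation}

We first bound the losses that a shuttle causes to its own journeys. By (S1) and \eqref{e-psi},
\[
\sum_zS_i(y,z)\psi(z,Z_i)\leq C_\theta D^2\Lambda^{-1}|S_i(y,\cdot)| .
\]
Call a journey \emph{self-blocked} if the shuttle is not clean, or $G_D(\gamma_i',Z_i\setminus\gamma_i')>c_0|\gamma_i'|/4$, or the first path meets $Z_i\setminus\gamma_i$, or the second meets $Z_i\setminus\gamma_i'$. By \eqref{e-shuttle}, the self-blocked journeys on one shuttle have expected total weight $o(D^2)$. By invariance, those with a given start have expected weight $o(w)$. So these two kinds of loss contribute to \eqref{e-loss} a sum of $n_1$ independent terms, each at most $CD^2/\Lambda$ and of mean $o(w)$. By the Chernoff bound, this sum is at most $\theta\alpha$.

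We turn to the losses caused by $U_i$. For a journey $\omega$ on shuttle $i$, define the measure
\[
\phi_\omega(U)=|Z_i\cap U|+\frac{8}{c_0D}\,G_D(\gamma_i',U)+\#\{\mbox{visits of $\omega$ to $U$}\}.
\]
Its total mass is at most $CD$. If $\omega$ is neither open nor self-blocked, then $\phi_\omega(U_i)\geq1$. By invariance,
\[
\E\sum_{\omega\ {\rm from}\ y}{\rm weight}(\omega)\,\phi_\omega(U)=w'K(y,U),
\]
where $K$ is an invariant stochastic matrix and $w'\leq CDw$. We take $K^*=Q^DK$, whose entries are at most $1/\Lambda$. By (C1) and the Chernoff bound,
\begin{equation}\label{e-all}
K^*\Big(x,\ N\cup\bigcup_jZ_j\Big)\leq C(\theta+\eta)/D\qquad\mbox{for all }x .
\end{equation}

Fix $x$. Summing over the journeys on shuttle $i$, define
\[
Y_i(U)=\sum_\omega Q^D(x,{\rm start}(\omega))\;{\rm weight}(\omega)\,\min\big\{1,\ \phi_\omega(U)+\psi({\rm end}(\omega),U)\big\}.
\]
The remaining part of the left side of \eqref{e-loss} is at most $2\sum_iY_i(U_i)$. The function $Y_i$ is subadditive and at most $CD^2/\Lambda$. For a fixed set $U$, (S2) and \eqref{e-psi} give
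\[
\E\,Y_i(U)\leq CDw\,K^*(x,U)+C_\theta Dw\,|U\setminus N|/n .
\]

Split $U_i$ into $U_i^-=N\cup\bigcup_{j<i}Z_j$ and $U_i^+=\bigcup_{j>i}Z_j$. Both sets have at most $C\eta n/D$ vertices outside $N$. Replace $Y_i(U_i^\pm)$ by zero if $K^*(x,U_i^\pm)$ exceeds the right side of \eqref{e-all}. This changes nothing when \eqref{e-all} holds. Expose the shuttles in increasing order for $U_i^-$, and in decreasing order for $U_i^+$. Each term then has conditional mean at most $(C\theta+C_\theta\eta)w$, and the Chernoff bound proves \eqref{e-loss}.
\end{proof}

\subsection{The mixing time}
\begin{proof}[Proof of Proposition~\ref{p-mix}]
Let $\zeta$ be twice the larger of the smoothness constants of the rows of $F$ and $T$. It does not depend on $\theta$ or $\eta$. Fix $\theta$ and $\eta$ as in Lemma~\ref{l-mass}. From now on they are absolute constants, and $c\leq\alpha\leq C$. Fix shuttles for which Lemmas~\ref{l-norm} and~\ref{l-mass} hold.

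\medskip\noindent\emph{One round.} If $\mu$ is $\zeta$-smooth, then so is $\mu S'T'$. Indeed, it is dominated by the $(\zeta/2)$-smooth measure $\mu ST$, and has at least half of its mass. Applying Lemma~\ref{l-mass} twice, we see that $FS'T'S'T'$ has row sums at least a constant $c_3>0$.

By Lemma~\ref{l-journey}, this matrix is the kernel of a randomized rule for $P$, of duration $t_1\leq CD/\epsilon$. After acceptance, let the chain run on until time $t_1$. Scale down the rows of the resulting matrix so that each has sum exactly $c_3$, and call it $A$. Then
\[
0\leq A\leq P^{t_1},\qquad A\leq FS'\,(TST)\sum_{j\leq t_1}P^j .
\]
Write $TST=\alpha T\Pi T+T(S-\alpha\Pi)T$. In the last bound, the first term contributes a matrix with entries at most $CD^6/n$. The second contributes a matrix of norm at most $CD^6e^{-h/4}\leq e^{-h/5}$. Hence, for every measure $\mu\geq0$, we can write $\mu A=\mu'+\mu''$ with
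\begin{equation}\label{e-split}
0\leq\mu'\leq CD^6|\mu|\,u,\qquad \mu''\geq0,\qquad\|\mu''\|\leq e^{-h/5}\|\mu\| .
\end{equation}

\medskip\noindent\emph{Iteration.} The matrix $\bar A=P^{t_1}-A$ is nonnegative, with row sums $1-c_3$ and norm at most one. Let $k=\lceil C(1+m/h)\rceil$, and expand $\delta_x(A+\bar A)^k$ as a sum over words. Each time $A$ is applied, set aside the part $\mu'$ given by \eqref{e-split}. The parts set aside in one round sum to at most $CD^6u$, and this bound is preserved by $P$.

What remains is one measure for each word. If the word has $i$ letters $A$, this measure has mass at most $c_3^i(1-c_3)^{k-i}$ and norm at most $e^{-hi/5}$. The words with $i<c_3k/2$ contribute mass at most $1/2$. Since $h\to\infty$, the others contribute norm at most $2^ke^{-c_3kh/10}\leq n^{-1/2}$. Also $k\leq CD$ by \eqref{e-sizes}. So there is a measure $f$ with
\[
0\leq f\leq\delta_xP^{kt_1},\qquad |f|\geq1/2,\qquad\|f\|\leq CD^7/\sqrt n .
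\]

\medskip\noindent\emph{The last journey.} Let $t_2$ be the duration of $F$. Write $F=\sum_{j\leq t_2}F_j$ according to the time of acceptance, so that $F_j\leq P^j$. The measure $\mu=fF$ is $\zeta$-smooth and has mass at least $c$. Put
\[
g=\sum_jfF_j\,S\,P^{t_2-j},\qquad g'=\sum_jfF_j\,S'\,P^{t_2-j}.
\]
Then $g'\leq g$ and $g'\leq\delta_xP^{t_3}$, where $t_3=kt_1+t_2+t$. Lemmas~\ref{l-norm} and~\ref{l-mass} give
\[
\big\|\,g-\alpha|\mu|u\,\big\|_1\leq(t_2+1)\sqrt n\,\|f\|\,\Lambda^{-1/4}=o(1),\qquad |g'|\geq0.8\,\alpha|\mu|\geq c .
\]
It follows that $g'/|g'|$ is within total variation distance $1/4+o(1)\leq1/3$ of $u$. This holds for every starting vertex $x$. Any two rows of $P^{t_3}$ therefore have total variation distance at most $1-c$. Hence $\tau(P)\leq Ct_3$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
If $n$ is bounded or $n<D^{10000}$, both bounds follow from \eqref{e-classical}. Otherwise we apply Proposition~\ref{p-mix}.

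For the first bound take $\epsilon=1/D$. Use the empty core if $m<C_*\log D\log\Lambda$, and the core of Proposition~\ref{p-core} if not. In both cases $m/h\leq C\log D$, so $\tau^\star\leq CD^2\log D$.

For the second bound take $\epsilon=1/D^2$ and the empty core. Then $m/h\leq2D$ by \eqref{e-sizes}, so $\tau^\star_{\rm rev}\leq CD^4$.
\end{proof}

\section{Conclusions}\label{s-concl}
The largest value of $\tau^\star$ over vertex-transitive graphs of diameter $D$ lies between $cD^2$ and $CD^2\log D$. The fastest reversible chain also mixes in a time bounded by a function of $D$, but the fastest invariant chain does not. Symmetry enters our construction through its law, which spreads the wires evenly over the graph. The individual chain keeps none of it.

We do not know whether the factor $\log D$ is needed. It arises in \eqref{e-length}, where each dyadic scale of connectors can contribute the same total length. For reversible chains we know only that the correct exponent of $D$ lies between $2$ and $4$. The constant in the first bound of Theorem~\ref{t-main} is not effective, because the constant in \cite{TT} is not. Finally, it would be interesting to know whether the theorem extends to graphs without symmetry, with the diameter replaced by the path length and congestion of a multicommodity flow.

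\end{document}
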